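\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\ve{\varepsilon}
\def\EE{\mathbf E}
\def\PP{\mathbf P}
\def\cC{\mathcal C}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[Lyapunov exponents on a strip with singular disorder]
{A polynomial lower bound for the Lyapunov exponents on a strip with singular disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model on a strip of width $W$ at a fixed disorder, allowing the site distribution to be singular and to have atoms.
We show that the positive Lyapunov exponents are at least $W^{-C}$, outside a set of energies of polynomially small measure, as soon as the distribution has a H\"older continuous component or, more generally, polynomial mass at small scales. It may be purely atomic.
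No Wegner estimate at a fixed energy is needed.
The proof builds absorbing barriers out of small discrete steps of the potential, by an integration by parts on the Boolean cube.
\end{abstract}
\maketitle

\section{Introduction}

Let
\be\label{1.1}
H=\Delta+V
\ee
be the Anderson model on $\mathbb Z\times\mathbb Z_W$. The $V_x$ are independent with a common law $\mu$, which we assume compactly supported and not a point mass. Denote by $\gamma_W(E)$ the smallest of the $W$ non-negative Lyapunov exponents at the energy $E$. Its inverse is the localization length.

Positivity of $\gamma_W$ and localization are classical, also for singular $\mu$; see \cite{GM}, \cite{KLS}. These arguments give no rate in $W$. For $\mu$ of bounded density, Bourgain \cite{B} proved $\gamma_W\geq C^{-W(\log W)^4}$, using barriers that occur with exponentially small probability. He suggested that the true behavior is a power of $W$, and noted that his method depends on a Wegner estimate. The problem was studied further in \cite{BGV1}, \cite{BGV2}. Polynomial bounds are known for band matrices and block models \cite{S}, \cite{CS}, \cite{CPSS}, \cite{D1}, \cite{D2}, where one can change variables in a large number of absolutely continuous entries. The recent preprint \cite{O} obtains pure point spectrum on $\mathbb Z^2$ for the uniform law, again through continuous variations of the potential. For singular laws there is the multi-scale theory at the spectral edge (see \cite{BK}, \cite{LLZ}), but we know of no bound polynomial in $W$ in the bulk of the spectrum.

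The purpose of this Note is to prove such a bound. The relevant quantity is the variance of $\mu$ below the scale $\delta$,
\be\label{1.2}
v(\delta)=\iint_{|s-s'|\leq\delta}|s-s'|^2\,d\mu(s)\,d\mu(s').
\ee
We show (Theorem \ref{Theorem7}) that for every interval $I$ of length one and all $0<\delta<1$,
\be\label{1.3}
\mes\{E\in I:\ \gamma_W(E)<\delta\,v(\delta)\}\leq C_\mu W\delta^{c},
\ee
where $c>0$ is an absolute constant. Hence the localization length is polynomial in $W$, off a polynomially small set of energies, whenever
\be\label{1.4}
v(\delta)\geq\delta^p\quad\text{for some $p$ and all small $\delta$}.
\ee
This condition holds for every law with a H\"older continuous component, however small its mass and its exponent. Examples are Cantor laws, and mixtures of a Bernoulli law with a Cantor law. It also holds for purely atomic laws such as $\sum_{k\geq1}2^{-k}\delta_{2^{-k}}$. Another consequence is that every $\mu$ which is not purely atomic destroys the absolutely continuous spectrum on graphs of slow power growth (Corollary \ref{Corollary9}).

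Two limitations should be stated. For finitely supported laws, in particular the pure Bernoulli law, $v(\delta)=0$ for small $\delta$, and \eqref{1.3} says nothing. Also, we do not treat every energy. In the generality of our Green's function estimates this cannot be avoided (see the final Remark). The exponents are very poor and we have not tried to improve them.

The proof goes as follows. By a martingale bound, the reflection matrix of a long strip, averaged over the potential further out, hardly depends on the potential in a typical block. Suppose we could add a constant $\zeta$ to the potential on that block at little cost. Analyticity in $\zeta$ would then allow us to make $\zeta$ imaginary, and the block would become an absorbing barrier. In front of such a barrier the reflection matrix visibly depends on each site that the wave reaches. Hence the wave does not get that far. For singular $\mu$ no shift is available, and we imitate one by switching many small steps of the potential. The main difficulty is that some of these steps are resonant. They are avoided by a rule which depends on the potential itself, and the cost of this rule is controlled in Lemma \ref{Lemma2}.

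Several ingredients have a history. Trading real randomness for absorption goes back to Lloyd \cite{Ll}, and absorbing probes together with analyticity in a common closing parameter are central in \cite{O}. The use of monotone Bernoulli steps in place of spectral averaging comes from \cite{BK}, and their extraction from a general law from \cite{AGKW}. The integration by parts is the standard one on the Boolean cube \cite{P}.

\section{Use of absorbing potentials}

We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Constants $C$, and those implicit in $\lesssim$, depend only on $\mu$.

Let $A$ be a real symmetric matrix and $\Theta\geq0$ a diagonal matrix, called the \emph{absorption}. The symmetric matrix $G=(A-E-i\Theta)^{-1}$ exists for all real $E$ if $\Theta>0$, and for all but finitely many $E$ in general. From $\Im G=G^*\Theta G$ we get
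\be\label{2.1}
\rho_x:=\Im G_{xx}=\|\Theta^{1/2}Ge_x\|^2,\qquad \|\Theta^{1/2}G\Theta^{1/2}\|\leq1 .
\ee
If a number $s$ is added to the diagonal entry at $x$, the new inverse $G'$ satisfies
\be\label{2.2}
G'=G-\frac{s}{1+sG_{xx}}\,(Ge_x)(Ge_x)^T,\qquad G'e_x=\frac{Ge_x}{1+sG_{xx}}.
\ee
For a real vector $u$, the function $u^T(A-z-i\Theta)^{-1}u$, $\Im z>0$, is the Borel transform of a positive measure of mass $\|u\|^2$. By polarization and the weak type $(1,1)$ inequality for such transforms \cite{Lo},
\be\label{2.3}
\int_{\mathbb R}\rho_x\,dE\leq\pi,\qquad \mes\{E:\ |G_{xy}|>s\}\lesssim s^{-1}.
\ee
We stress that \eqref{2.3} will only be applied when $A$ and $\Theta$ do not depend on $E$.

\begin{lemma}\label{Lemma1}
Let $G'$ have absorption at least $\Theta>0$, and let $u=G'(e_x+f)$. Then
\be\label{2.4}
|G'_{xx}-u_x|\leq\|\Theta^{1/2}u\|\,\|\Theta^{-1/2}f\|+\|\Theta^{-1/2}f\|^2 .
\ee
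In particular, let $G$ have absorption at least $\Theta$, and let $G'$ be obtained from it by adding a diagonal matrix $U$ with $\Im U\leq0$ and $|U|\leq\kappa\Theta$, $\kappa\geq1$. Then
\be\label{2.5}
\rho'_x\leq3\kappa^2\rho_x .
\ee
\end{lemma}

\begin{proof}
We have $G'e_x=u-G'f$. By symmetry, $G'_{xx}=u_x-u^Tf+f^TG'f$, and \eqref{2.4} follows from \eqref{2.1}. For \eqref{2.5} take $u=Ge_x$ and $f=Uu$.
\end{proof}

\section{Selection of small steps}

From now on $H=H_0+V$ acts on the sites $[1,L]\times[1,W]$, and $P_j$ is the projection on the $j$th column. We only assume that $H_0$ is a non-random real symmetric matrix with
\be\label{3.1}
P_jH_0P_{j'}=0\ \text{ if }|j-j'|\geq2,\qquad \|P_jH_0P_{j+1}\|\leq1 .
\ee
The energy $E$ is taken uniformly distributed on an interval $I$ of length one, independently of everything else. The symbols $\PP,\EE$ include this randomness.

Let $Q\geq W$ be an integer, larger than a constant $Q_0(\mu)$. Fix $\delta\leq Q^{-4000}$ with $v=v(\delta)>0$ and set
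\be\label{3.2}
\begin{gathered}
\tau=Q^{25},\quad n=Q^{45},\quad m=Q^{700},\quad K=Q^{750},\\
T=Q^{-575},\quad \eta=Q^{-625},\quad \ell=\lceil1/v\rceil .
\end{gathered}
\ee
A \emph{cell} consists of $\ell$ consecutive columns and a \emph{block} of $m$ consecutive cells. A \emph{stage} is one column, its \emph{probe}, followed by a block. The strip consists of column $1$, then $n$ stages, then column $L$. Thus
\be\label{3.3}
L=2+n(1+m\ell)\leq\frac1{\delta v}.
\ee

At a site $x$ of a cell we generate $V_x$ as follows. Draw $s,s'$ independently from $\mu$. If $|s-s'|\leq\delta$, put $b_x=\min(s,s')$ and $d_x=|s-s'|$. Otherwise put $b_x=s$ and $d_x=0$. With an independent fair bit $\omega_x\in\{0,1\}$, the variable
$$
V_x=b_x+d_x\omega_x
$$
has law $\mu$. Moreover $w_x=d_x^2$ has mean $v$. We call $(b_x,d_x,\omega_x)$ the \emph{data} at $x$. Outside the cells the data is just $V_x$.

Define a diagonal matrix $\Gamma>0$ by $\Gamma_x=w_x+1$ in the first and last column of each cell, $\Gamma_x=w_x+v$ in the rest of the cell, and $\Gamma_x=1$ outside the cells. It depends neither on $E$ nor on the bits. For each cell $\cC$,
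\be\label{3.4}
\EE\sum_{x\in\cC}w_x\leq2W,\qquad\text{and}\qquad \EE\tr\Gamma\lesssim nmW .
\ee

Let $g$ be the inverse of the restriction of $H-E-i\Gamma$ to $\cC$, and let $g^x$ be the same matrix with $\omega_x$ set to $0$. With $\chi(s)=\min(1,(2-s)_+)$, define
\be\label{3.5}
a_x=\chi\Big(\sqrt{\Im g^x_{xx}/\tau}\Big)\,\chi\big(100\,d_x|g^x_{xx}|\big),\qquad x\in\cC .
\ee
Thus $a_x$ depends only on $E$ and the data in $\cC$, and not on $\omega_x$. By \eqref{2.2}, for either value of $\omega_x$,
\be\label{3.6}
a_x>0\quad\Longrightarrow\quad \Im g_{xx}\leq5\tau,\quad d_x|g_{xx}|\leq\tfrac1{49}.
\ee
By \eqref{2.3}, for all values of the data,
\be\label{3.7}
\mes\{E:\ a_x<1\}\lesssim\tau^{-1}.
\ee

For a function $h$ of the bits, write $\nabla_xh=h|_{\omega_x=1}-h|_{\omega_x=0}$. Note that $\nabla_xa_y=0$ unless $x,y$ are distinct sites of the same cell. Let $\mathbb E_\omega$ denote the average over the bits.

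\begin{lemma}\label{Lemma2}
For all $E$ and all data,
\begin{align}
\sum_x d_xa_x|\nabla_xa_y|&\lesssim1,\label{3.8}\\
\mathbb E_\omega\sum_y d_xd_y|\nabla_ya_x|\,|\nabla_xa_y|&\lesssim\tau w_x .\label{3.9}
\end{align}
\end{lemma}

\begin{proof}
Fix $x\neq y$ in one cell, and fix all the other bits. Then $a_x$ is a function of $\omega_y$ alone and $a_y$ of $\omega_x$ alone. So if $\nabla_ya_x\nabla_xa_y\neq0$, there is a value of $(\omega_x,\omega_y)$ at which both $a_x>0$ and $a_y>0$. If $a_x\nabla_xa_y\neq0$ the same is true, without changing $\omega_y$. Call this the reference configuration. Let $\beta$ be the value of $|g_{xy}|$ there, and put $\sigma=d_xd_y\beta^2$. We claim that
\be\label{3.10}
|\nabla_xa_y|\lesssim\min(1,d_x\beta+\sigma),\qquad |\nabla_xa_y|\lesssim d_x\beta^2/\tau .
\ee
The same then holds with $x$ and $y$ exchanged.

Since $d_y\leq1/\tau$, we have $\sigma\leq d_x\beta^2/\tau$, and \eqref{3.10} is trivial if $\sigma\geq\frac1{100}$. Assume $\sigma<\frac1{100}$. Starting from the reference configuration, set $\omega_y=0$. By \eqref{2.2} and \eqref{3.6} we then have
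$$
|g_{xy}|\leq2\beta,\qquad d_x|g_{xx}|\leq\tfrac1{49}+2\sigma\leq\tfrac12,\qquad
\|\Gamma^{1/2}ge_x\|\leq\sqrt{5\tau}\,(1+2d_y\beta).
$$
Now flip $\omega_x$. By \eqref{2.2} again, $g_{yy}$ changes by at most $8d_x\beta^2$, while $\sqrt{\Im g_{yy}}=\|\Gamma^{1/2}ge_y\|$ changes by at most $C\sqrt\tau\,(d_x\beta+\sigma)$. Both $\chi(s)$ and $\chi(\sqrt s)$ are Lipschitz. Hence the first factor of $a_y$ changes by at most $C\min(d_x\beta+\sigma,\,d_x\beta^2/\tau)$ and the second by at most $C\sigma$. This proves \eqref{3.10}.

Next, $\min(1,d_x\beta+\sigma)\min(1,d_y\beta+\sigma)\leq4\sigma$. So the $y$th term in \eqref{3.9} is at most $Cw_xw_y\beta^2$. The reference configuration is one of four, and therefore the left side of \eqref{3.9} is at most
$$
Cw_x\,\mathbb E_\omega\Big[1_{a_x>0}\sum_yw_y|g_{xy}|^2\Big]\lesssim\tau w_x,
$$
by \eqref{2.1}, \eqref{3.6} and $w\leq\Gamma$.

For \eqref{3.8}, consider a non-zero term. The given configuration differs from the reference one at most in $\omega_x$. So at the given configuration
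$$
|g_{xy}|\geq\beta/2,\qquad \Im g_{yy}\lesssim\tau(1+d_x\beta)^2 .
$$
If $d_x\beta\leq1$, then \eqref{3.10} gives $d_x|\nabla_xa_y|\lesssim w_x\beta^2/\tau\lesssim w_x\beta^2/\Im g_{yy}$. If $d_x\beta>1$, then $d_x|\nabla_xa_y|\leq1/\tau\lesssim w_x\beta^2/\Im g_{yy}$. It remains to sum over $x$, using $\sum_xw_x|g_{xy}|^2\leq\Im g_{yy}$.
\end{proof}

\section{Construction of barriers}

Fix a stage, with block $B$, and let $S\subset B$ be a non-random union of cells. We denote by $wa1_S$ the diagonal matrix with entries $w_xa_x$ on $S$ and zero elsewhere. The next lemma allows us to insert it as an absorbing potential.

\begin{lemma}\label{Lemma3}
Let $0\leq Y\leq\Pi$ be non-random diagonal matrices such that $\Pi=0$ on $S$ and $Y$ has rank at most $W$. For $\Im\zeta\leq0$ put
$$
R(\zeta)=Y^{1/2}\big(H-E-i\Gamma/K-i\Pi+\zeta\,wa1_S\big)^{-1}Y^{1/2}.
$$
Let $\mathbb E'$ be the average over the data at some set of sites outside $B$, possibly empty. Let $\Phi$ be a matrix with $\|\Phi\|_2\leq\sqrt W$, depending only on $E$ and the remaining data outside $B$. Then $\phi(\zeta)=\EE\|\mathbb E'R(\zeta)-\Phi\|_2^2$ satisfies
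\be\label{4.1}
\phi(-i\eta)\leq\phi(0)+CQ^{-49}.
\ee
\end{lemma}

\begin{proof}
By \eqref{2.1}, $\|R\|_2\leq\sqrt W$, so that $\phi\leq4W$. The function $R$ is bounded and holomorphic on the closed lower half plane. By the Poisson formula and Jensen's inequality,
$$
\phi(-i\eta)\leq\frac1\pi\int\frac{\eta\,\phi(t)}{t^2+\eta^2}\,dt
\leq\phi(0)+T\sup_{|t|\leq T}|\phi'(t)|+4W\frac\eta T .
$$
The last term is at most $4Q^{-49}$. It remains to bound $\phi'(t)$ for real $|t|\leq T$.

For $U\in\mathbb R^S$, let $G(U)$, $\rho_x(U)$ and $F(U)=\|\mathbb E'R-\Phi\|_2^2$ be the quantities obtained when the potential $V+\zeta wa$ on $S$ is replaced by $U$. With $\psi=Y^{1/2}G(U)e_x$ we have $\partial_xR=-\psi\psi^T$, $\partial_x^2R=2G_{xx}\psi\psi^T$ and $\|\psi\|^2\leq\rho_x$. Hence
\be\label{4.2}
|\partial_xF|\lesssim\sqrt W\,\mathbb E'\rho_x,\qquad
|\partial_x^2F|\lesssim\sqrt W\,\mathbb E'\big[\rho_x|G_{xx}|\big].
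\ee
Put $h=F(V+twa)$. Since $a$ on $S$ does not involve the variables averaged in $\mathbb E'$,
$$
\phi'(t)=\EE\sum_{x\in S}w_xa_x\,(\partial_xF)(V+twa).
$$

We replace the derivatives by differences. Let $\omega^x$ be $\omega$ with the bit at $x$ flipped. Passing from $\omega$ to $\omega^x$, first change $V$ and then change $a$. This gives
$$
\nabla_xh=d_x\,(\partial_xF)(V+twa)+e_1(x)+e_2(x).
$$
Here $|e_1(x)|\leq d_x^2\sup|\partial_x^2F|$, with the supremum over the segment that joins $V(\omega)+twa(\omega)$ to $V(\omega^x)+twa(\omega)$. The second error satisfies
$$
|e_2(x)|\leq T\sum_{y\in S}w_y|\nabla_xa_y|\ \sup_{|U|\leq Tw}\big|(\partial_yF)(V(\omega^x)+U)\big| .
$$
Therefore
\be\label{4.3}
|\phi'(t)|\leq\Big|\EE\sum_{x\in S}d_xa_x\nabla_xh\Big|
+\EE\sum_{x\in S}d_xa_x|e_1(x)|+\EE\sum_{x\in S}d_xa_x|e_2(x)| .
\ee

\emph{The main term.} Put $\ve_x=2\omega_x-1$ and $u_x=d_xa_x$. Since $u_x$ does not depend on $\omega_x$, we have $\mathbb E_\omega[u_x\nabla_xh]=2\,\mathbb E_\omega[\ve_xu_xh]$ and
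$$
\mathbb E_\omega\Big(\sum_{x\in S}\ve_xu_x\Big)^2=\sum_{x\in S}\mathbb E_\omega u_x^2+\frac14\sum_{\substack{x,y\in S\\x\neq y}}\mathbb E_\omega[\nabla_yu_x\nabla_xu_y].
$$
By \eqref{3.9} and \eqref{3.4}, the expectation of this is $O(\tau mW)$. As $|h|\leq4W$, the first term of \eqref{4.3} is at most $CW^{3/2}\sqrt{\tau m}$.

\emph{The error $e_1$.} Let $x$ lie in the cell $\cC\subset S$, with $a_x>0$. We apply \eqref{2.4} to $G'=G(V+twa)$, with $\Theta=\Gamma/K$ and $u=ge_x$ extended by zero. On $\cC$ we have $|f|\leq2\Gamma|u|$. Outside $\cC$ the vector $f$ is supported on the two adjacent columns, where it comes from hopping out of the end columns of $\cC$. On these four columns $\Gamma\geq1$. Thus $\|\Gamma^{-1/2}f\|\leq3\|\Gamma^{1/2}u\|$, and \eqref{3.6} gives
$$
|G'_{xx}-g_{xx}|\lesssim K\tau ,
$$
whatever the data outside $\cC$. In particular $\rho'_x\lesssim K\tau$ and $d_x|G'_{xx}|\leq\frac12$. By \eqref{2.2}, along the segment $\rho_x$ and $|G_{xx}|$ increase by at most a factor $4$. Hence, by \eqref{4.2} and \eqref{3.6},
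$$
d_xa_x|e_1(x)|\lesssim w_x\sqrt W\,K\tau\big(\min(1,\delta|g_{xx}|)+\delta K\tau\big).
$$
By \eqref{2.3}, $\int_I\min(1,\delta|g_{xx}|)\,dE\lesssim\sqrt\delta$. So the second term of \eqref{4.3} is at most $CW^{3/2}mK^2\tau^2\sqrt\delta$.

\emph{The error $e_2$.} By \eqref{4.2} and \eqref{2.5}, the supremum in the bound for $e_2$ is at most $C\sqrt W(KT)^2\,\mathbb E'\rho_y(V(\omega^x))$. The flip $\omega\mapsto\omega^x$ preserves the measure and changes neither $a_x$ nor $\nabla_xa_y$. So we may replace $\omega^x$ by $\omega$, and then sum over $x$ using \eqref{3.8}. With \eqref{2.3} and \eqref{3.4}, the third term of \eqref{4.3} is at most
$$
C\sqrt W\,T(KT)^2\,\EE\sum_{y\in S}w_y\rho_y(V)\lesssim W^{3/2}mT(KT)^2 .
$$

Altogether, by \eqref{3.2},
$$
T|\phi'(t)|\lesssim W^{3/2}\big(Q^{-212}+Q^{-325}+Q^{-100}\big)\lesssim Q^{-98}.
$$
This proves \eqref{4.1}.
\end{proof}

In the rest of the proof we use the notation
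\be\label{4.4}
\begin{gathered}
G^S=\big(H-E-i\Gamma/K-iP_1-iP_L-i\eta\,wa1_S\big)^{-1},\\
r^S=P_1G^SP_1,\qquad \psi^S_x=P_1G^Se_x .
\end{gathered}
\ee
The superscript is omitted when $S=\emptyset$. We also abbreviate $\langle X\rangle=\EE\min(1,X)$.

Because $a$ depends on $E$, we cannot apply \eqref{2.3} to $G^S$. However, Lemma \ref{Lemma3} gives a substitute:
\be\label{4.5}
\PP\big[|G^S_{xx}|>s\big]\lesssim s^{-1}+Q^{-49}\qquad(x\notin S,\ s\geq1).
\ee
To see this, take $Y=s^{-1}e_xe_x^T$, $\Pi=P_1+P_L+Y$, $\Phi=0$, and no average $\mathbb E'$. By \eqref{2.2}, the only entry of $R(-i\eta)$ is $z/(1-iz)$ with $z=G^S_{xx}/s$, and similarly for $R(0)$ with $z=G_{xx}/s$. Since $\Im z\geq0$, the modulus of this entry is at most $\min(1,|z|)$, and it is at least $\frac12$ if $|z|\geq1$. Thus $\phi(0)\lesssim1/s$ by \eqref{2.3}, and \eqref{4.5} follows from \eqref{4.1}.

We now check that the absorber screens off everything behind it. This is not obvious, because the sites with $w_x>0$ may be very sparse and they are correlated with the potential.

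\begin{lemma}\label{Lemma4}
Let $\mathbb E'$ be the average over all the data to the right of $B$. There is a non-random union of cells $S\subset B$ such that
\be\label{4.6}
\EE\|r^S-\mathbb E'r^S\|_2\lesssim Q^{-23}.
\ee
\end{lemma}

\begin{proof}
For a cell $\cC\subset B$ put $S=B\setminus\cC$, $\Theta_\cC=\eta\,wa1_\cC$ and $M_\cC=\Theta_\cC^{1/2}G^S\Theta_\cC^{1/2}$. Let $\Omega_\cC$ be the event $\|M_\cC\|\leq1$. By \eqref{2.1} and \eqref{2.5},
$$
\|M_\cC\|^2\leq\eta^2K\sum_{y\in\cC}w_y\Im G^S_{yy}
\leq3\eta^2K(KT)^2\sum_{y\in\cC}w_y\Im G_{yy}.
$$
Hence, by \eqref{2.3}, for all values of the data,
\be\label{4.7}
\mes\{E:\ \Omega_\cC\text{ fails}\}\lesssim Q^{-150}\sum_{y\in\cC}w_y .
\ee
The resolvent identity gives $\Theta_\cC^{1/2}G^SP_1=(1-iM_\cC)\,\Theta_\cC^{1/2}G^BP_1$. Moreover $\sum_\cC\|\Theta_\cC^{1/2}G^BP_1\|_2^2\leq\tr\Im r^B\leq W$. It follows that
\be\label{4.8}
\eta\sum_{\cC\subset B}\sum_{x\in\cC}w_xZ_x\leq4W,\qquad\text{where }\ Z_x=a_x1_{\Omega_\cC}\|\psi_x^{B\setminus\cC}\|^2 .
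\ee

Fix $x\in\cC$. Replace the data at $x$ by an independent sample from its law weighted by $w_x/v$, and mark the resulting quantities with a tilde. Then $\EE[w_xZ_x]=v\,\EE\tilde Z_x$. The block has at least $mW/v$ sites. So by \eqref{4.8}, the average of $\EE\tilde Z_x$ over $x\in B$ is at most $4/(\eta m)=4Q^{-75}$.

This replacement does not affect $a$ on $S=B\setminus\cC$. It therefore changes only one diagonal entry of $(G^S)^{-1}$, by a number $s=O(1)$. By \eqref{2.2}, $\psi_x^S=(1+sG^S_{xx})\tilde\psi^S_x$. Consequently
$$
\big\langle\|\psi^S_x\|^2\big\rangle\lesssim\tau^2\,\EE\tilde Z_x+\PP\big[|G^S_{xx}|>\tau\big]+\PP[\tilde a_x<1]+\PP[\tilde\Omega_\cC\text{ fails}].
$$
The three probabilities are $O(Q^{-25})$, by \eqref{4.5}, \eqref{3.7} and \eqref{4.7}. Thus the average of the left side over $x\in B$ is $O(Q^{-25})$. We can therefore choose a cell $\cC$ and two adjacent columns $j,j+1$ in it such that, for $S=B\setminus\cC$,
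\be\label{4.9}
\langle X^2\rangle\lesssim WQ^{-25},\qquad X=\|(P_j+P_{j+1})G^SP_1\|_2 .
\ee

Finally, resample all the data to the right of $B$, obtaining $\hat G^S$, $\hat r^S$ and $\hat X$. Let $P=P_1+\dots+P_j$. The inverses of $G^S$ and $\hat G^S$ differ only by a diagonal matrix supported to the right of $B$. Hence
$$
r^S-\hat r^S=P_1G^S\,[P,H_0]\,\hat G^SP_1 .
$$
By \eqref{3.1}, $\|r^S-\hat r^S\|_2\leq\min(2\sqrt W,X\hat X)$. Since $2X\hat X\leq X^2+\hat X^2$, \eqref{4.6} follows from \eqref{4.9}.
\end{proof}

\section{Restricted Green's function estimates}

We first bound the transmission between two absorbing ends.

\begin{lemma}\label{Lemma5}
With the notation of \S3,
\be\label{5.1}
\EE\,\big\|P_L(H-E-iP_1-iP_L)^{-1}P_1\big\|\lesssim Q^{-1}.
\ee
\end{lemma}

\begin{proof}
Let $r_k$ be the conditional expectation of $r=P_1GP_1$, given $E$ and the data in column $1$ and in the first $k$ stages. Since $\|r\|_2^2\leq W$ and martingale increments are orthogonal, there is $1\leq k\leq n$ with
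$$
\EE\|r_k-r_{k-1}\|_2^2\leq W/n\leq Q^{-44}.
$$
Take $B$ to be the block of this stage, and let $S$ and $\mathbb E'$ be as in Lemma \ref{Lemma4}. Then $\mathbb E'r=r_k$. Lemma \ref{Lemma3}, with $Y=P_1$, $\Pi=P_1+P_L$ and $\Phi=r_{k-1}$, gives $\EE\|\mathbb E'r^S-r_{k-1}\|_2^2\lesssim Q^{-44}$. Together with \eqref{4.6},
\be\label{5.2}
\EE\|r^S-r_{k-1}\|_2\lesssim Q^{-22}.
\ee

Let column $j$ be the probe of stage $k$, and let $x$ be one of its sites. Replace $V_x$ by an independent copy $V_x+s$. This affects neither $r_{k-1}$, nor $a$, nor $\Gamma$. By \eqref{5.2} and \eqref{2.2},
$$
\EE\,\frac{\|\psi^S_x\|^2}{|s|^{-1}+|G^S_{xx}|}\leq\EE\,\frac{|s|\,\|\psi^S_x\|^2}{|1+sG^S_{xx}|}\lesssim Q^{-22}.
$$
As $\mu$ is not a point mass, there is $c_\mu>0$ such that $|s|\geq c_\mu$ with probability at least $c_\mu$, whatever the value of $V_x$. Using \eqref{4.5} at the level $Q^{11}$, we get $\langle\|\psi^S_x\|^2\rangle\lesssim Q^{-11}$. Summing over the probe,
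\be\label{5.3}
\big\langle\|P_jG^SP_1\|_2^2\big\rangle\lesssim Q^{-10}.
\ee

Let $G^\circ$ be the inverse of the restriction of $H-E-i\Gamma/K-iP_1$ to the columns before $j$, and put $r^\circ=P_1G^\circ P_1$. By the resolvent identity,
$$
r^S-r^\circ=-P_1G^\circ P_{j-1}H_0P_jG^SP_1 .
$$
By \eqref{2.1} and \eqref{2.3}, $\EE\|P_1G^\circ P_{j-1}\|_2^2\leq\pi W$. We also have $\|r^S-r^\circ\|_2\leq2\sqrt W$, and $\min(1,XX')\leq(1+X')\min(1,X)$ for $X,X'\geq0$. So \eqref{5.3} and the Cauchy--Schwarz inequality give $\EE\|r^S-r^\circ\|_2\lesssim WQ^{-5}$. With \eqref{5.2},
\be\label{5.4}
\EE\|r_{k-1}-r^\circ\|_2\lesssim Q^{-4}.
\ee

On $W\times W$ contractions, the function $q(r)=\tr(\Im r-r^*r)$ is concave and has Lipschitz constant $3\sqrt W$ for $\|\cdot\|_2$. The identity $\Im G=G^*\Theta G$ shows that
$$
q(r)\geq\|P_LGP_1\|_2^2,\qquad
q(r^\circ)=\sum_x\frac{\Gamma_x}K\|P_1G^\circ e_x\|^2\leq\sum_x\frac{\Gamma_x}K\Im G^\circ_{xx}.
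$$
By \eqref{2.3} and \eqref{3.4}, $\EE q(r^\circ)\lesssim nmW/K\leq Q^{-4}$. Hence, by Jensen's inequality and \eqref{5.4},
\be\label{5.5}
\EE\|P_LGP_1\|_2^2\leq\EE q(r)\leq\EE q(r_{k-1})\lesssim Q^{-3}.
\ee

It remains to remove the auxiliary absorption $\Theta=\Gamma/K$. Put $X=\sum_x\Theta_x\Im G_{xx}$. As above, $\EE X\lesssim Q^{-4}$. By \eqref{2.1}, both $\|\Theta^{1/2}G\Theta^{1/2}\|^2$ and $\|\Theta^{1/2}G(P_1+P_L)\|^2$ are at most $X$. If $X\leq\frac14$, the inverse in \eqref{5.1} equals
$$
G-iG\Theta^{1/2}\big(1+i\Theta^{1/2}G\Theta^{1/2}\big)^{-1}\Theta^{1/2}G ,
$$
and the norm in \eqref{5.1} is at most $\|P_LGP_1\|+2X$. In any case that norm is at most $1$, by \eqref{2.1}. So it never exceeds $\|P_LGP_1\|+4X$, and \eqref{5.1} follows from \eqref{5.5}.
\end{proof}

Now let $H_0$ satisfy \eqref{3.1} on a half-infinite strip. Denote by $H_{[1,N]}$ the restriction of $H$ to the first $N$ columns, and put $G_N=(H_{[1,N]}-E)^{-1}$.

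\begin{lemma}\label{Lemma6}
For $N\geq L$, the norm $X_N=\|P_{N-L+1}G_NP_N\|$ satisfies
\be\label{5.6}
\EE X_N^{1/16}\lesssim WQ^{-1/16}.
\ee
\end{lemma}

\begin{proof}
Let $J$ consist of the last $L$ columns, and put $P=P_{N-L+1}$ and $\Pi=P+P_N$. By the Schur complement formula, the restriction of $G_N$ to $J$ is $(H_J-E-\Sigma)^{-1}$, where $\Sigma=P\Sigma P$ and
$$
\|\Sigma\|\leq\|P_{N-L}G_{N-L}P_{N-L}\|
$$
(with $\Sigma=0$ if $N=L$). Consider the following matrices on the range of $\Pi$:
$$
k=\Pi G_N\Pi,\qquad \hat k=\Pi(H_J-E-i\Pi)^{-1}\Pi,\qquad Z=i\Pi-\Sigma .
$$
Then $k=\hat k(1-Zk)=(1-kZ)\hat k$, and $Z$ commutes with $P$. Therefore
$$
[P,k]=(1-kZ)\,[P,\hat k]\,(1-Zk).
$$
Since $k$ and $\hat k$ are symmetric, this gives
$$
X_N\leq(1+\|\Sigma\|+\|k\|)^4\,\|P_N\hat kP\| .
$$
Applying \eqref{2.3} to each entry, $\EE(1+\|\Sigma\|+\|k\|)^{1/2}\lesssim W^2$. Now use the Cauchy--Schwarz inequality, and Lemma \ref{Lemma5} on $J$.
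\end{proof}

We can now prove \eqref{1.3}. The cross-section of the strip plays no role.

\begin{theorem}\label{Theorem7}
Let $\mu$ be compactly supported and not a point mass. Let $A$ be any real symmetric $W\times W$ matrix, and
$$
(H\psi)_j=\psi_{j-1}+\psi_{j+1}+(A+V_j)\psi_j ,
$$
where the diagonal matrices $V_j$ have independent entries of law $\mu$. Then for every interval $I$ of length one and every $0<\delta<1$,
$$
\mes\{E\in I:\ \gamma_W(E)<\delta\,v(\delta)\}\leq CW\delta^{c}.
$$
Here $c=1/64000$, and $C$ depends only on $\mu$.
\end{theorem}

\begin{proof}
Put $Q=\lfloor\delta^{-1/4000}\rfloor$. The claim is trivial unless $Q\geq W$, $Q>Q_0(\mu)$ and $v(\delta)>0$, so we may use the preceding lemmas.

Let $\Psi_j$ be the matrix solution of $H\Psi=E\Psi$ with $\Psi_0=0$ and $\Psi_1=1$. Then $P_1G_NP_N=-\Psi_{N+1}^{-1}$. So the transfer matrix over $N$ columns expands a $W$-dimensional subspace by at least $\|P_1G_NP_N\|^{-1}$, and its $W$th singular value is at least this large. On the other hand, the resolvent identity gives
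$$
\|P_1G_{jL}P_{jL}\|\leq X_LX_{2L}\cdots X_{jL}.
$$
Take logarithms and apply Jensen's inequality. With $\mathbb E_V$ the average over the potential, we obtain for almost every $E$
$$
e^{-L\gamma_W(E)/16}\leq\liminf_{j\to\infty}\frac1j\sum_{i=1}^j\mathbb E_VX_{iL}^{1/16}.
$$
By Fatou's lemma and \eqref{5.6},
$$
\int_Ie^{-L\gamma_W(E)/16}\,dE\lesssim WQ^{-1/16}\lesssim W\delta^c .
$$
If $\gamma_W(E)<\delta v(\delta)$, then $L\gamma_W(E)<1$ by \eqref{3.3}. The theorem follows.
\end{proof}

Let us verify the statements made about \eqref{1.4}. If $0\neq\nu\leq\mu$, then a partition into intervals of length $\delta$ and the Cauchy--Schwarz inequality give
\be\label{5.7}
(\nu\otimes\nu)\{|s-s'|\leq\delta\}\geq c_\nu\delta .
\ee
Suppose that $\nu$ is H\"older continuous of order $\alpha$. Then the pairs with $|s-s'|\leq c'\delta^{1/\alpha}$ carry at most half of this mass, if $c'$ is small. So $v(\delta)\geq c''\delta^{1+2/\alpha}$. For $\mu=\sum2^{-k}\delta_{2^{-k}}$, two neighboring atoms give $v(\delta)\gtrsim\delta^4$.

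Taking $\delta=W^{-(b+2)/c}$ in Theorem \ref{Theorem7}, and then using the Borel--Cantelli lemma, we obtain the polynomial bound.

\begin{corollary}\label{Corollary8}
Assume \eqref{1.4}. This holds in particular if $\mu$ has a H\"older continuous component. For every $b>1$ there is $C=C(b,p)$ such that, for large $W$, all the positive Lyapunov exponents of \eqref{1.1} are at least
$$
W^{-C}
$$
outside a set of energies of measure at most $W^{-b}$ in each unit interval. For almost every $E$, this bound holds for all sufficiently large $W$.
\end{corollary}

For absolutely continuous spectrum the exceptional energies do not matter, and it is enough to have \eqref{1.4} along a sequence of scales. The argument is of the type used in \cite{SS}.

\begin{corollary}\label{Corollary9}
There is an absolute constant $\beta>0$ with the following property. Consider a connected infinite graph of bounded degree, in which the sphere of radius $j$ about some vertex has $O(j^\beta)$ points. Let $\mu$ be compactly supported and not purely atomic. Then the Anderson model on this graph almost surely has no absolutely continuous spectrum.
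\end{corollary}

\begin{proof}
Divide $H$ by the maximal degree, which only dilates $\mu$. We have $v(\delta)\geq\delta^4$ along a sequence $\delta\to0$. Otherwise the pairs with $\delta/2<|s-s'|\leq\delta$ would have mass at most $4\delta^2$ for all small $\delta$. Summing over dyadic scales, this contradicts \eqref{5.7} for the non-atomic part $\nu$ of $\mu$.

Fix a vertex $x$. As the first column take a ball about the given center which contains $x$, and as further columns take the successive spheres. For $\delta$ in our sequence put $Q=\lfloor\delta^{-1/4000}\rfloor$. Then $L\leq\delta^{-5}$ by \eqref{3.3}. If $\beta=10^{-7}$ and $\delta$ is small, the first $L+1$ columns have at most $W=\lfloor Q^{1/64}\rfloor$ sites each. We fill them up with isolated sites, so that \eqref{3.1} holds.

Let $\mathcal G=(H-E-i0)^{-1}$ be the boundary value of the Green's function of the whole graph. Its entries obey the weak type bound in \eqref{2.3}. Since $G_L$ is real, the resolvent identity gives
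$$
\Im\mathcal G_{xx}\leq X_L\,\|P_{L+1}\mathcal Ge_x\| .
$$
Hence, by \eqref{5.6} and the Cauchy--Schwarz inequality,
$$
\EE(\Im\mathcal G_{xx})^{1/32}\lesssim WQ^{-1/32}\longrightarrow0 .
$$
So almost surely $\Im\mathcal G_{xx}=0$ for almost every $E$ and every $x$, which proves the claim.
\end{proof}

\begin{remark}
Under the sole assumption \eqref{3.1} there can be exceptional energies, even when \eqref{1.4} holds. Let the diagonal blocks of $H_0$ vanish, and let all entries of $P_jH_0P_{j+1}$ equal $1/W$. This is a one-channel coupling of the kind studied in \cite{Sa}. Let $\mu$ have an atom of mass $\frac12$ at $0$. With probability at least $1-N2^{-W}$, each of $N$ consecutive columns contains a site $x_j$ with $V_{x_j}=0$. Then $\psi=\sum_ji^je_{x_j}$ solves $H\psi=0$ on the interior columns. It has constant norm on the columns and carries a non-zero current. Thus at $E=0$ there is propagation over distances exponential in $W$. Whether the bound $\gamma_W\geq W^{-C}$ holds for \eqref{1.1} at every energy and for every $\mu$, including the Bernoulli law, is not settled here.
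\end{remark}

\end{document}
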